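\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{repA}{Theorem \ref{T:Natural}}
\newtheorem*{repB}{Theorem \ref{T:Main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ind}{ind}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}

\title{Diagrams for Diffeomorphisms of Trisected $4$--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A relative trisection diagram is known to determine a $4$--manifold up to diffeomorphism. We show that it also determines the diffeomorphisms of that manifold up to smooth isotopy. Each symmetry of a diagram has a canonical $4$--dimensional extension, every diffeomorphism fixing the boundary arises in this way after stabilization, and we give generators for the group of symmetries whose extensions are isotopic to the identity. The smooth mapping class group of any compact, connected, oriented $4$--manifold with connected or empty boundary is thus expressed in terms of curves on surfaces.
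\end{abstract}
\maketitle

\section{Introduction}

Trisections were introduced by Gay and Kirby \cite{GK}. Castro, Gay and Pinz\'on-Caicedo \cite[Theorem 3]{CGP} proved that trisected $4$--manifolds with connected boundary, up to diffeomorphism, correspond bijectively to relative trisection diagrams, up to diffeomorphism and handle slides. The theory has since been carried to nonorientable manifolds \cite{MN} and to higher dimensions \cite{Di}, and a complete set of moves on relative trisections is known \cite{CIMT}. The correspondence tells us when a diffeomorphism exists, but it does not single one out. The sectors are filled in using the Laudenbach--Po\'enaru theorem \cite{LP}, and already for $S^1\times B^3$ the resulting ambiguity is infinite \cite{BG}. In this paper we extend the correspondence from manifolds to isotopy classes of diffeomorphisms.

Manifolds are smooth, compact and oriented, diffeomorphisms preserve orientation, and corners are rounded as needed. We write $\Mod(M)$ for the group of diffeomorphisms of $M$ fixing a neighborhood of $\partial M$, modulo isotopy rel boundary. When $i,j,k$ index the pieces of a trisection, $\{i,j,k\}=\{1,2,3\}$. The main results require two definitions.

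\begin{definition}\label{D:Sym}
Given a system $\delta$ of disjoint curves on a surface $\Sigma$, let $C_\delta$ be the compression body obtained from $\Sigma\times I$ by attaching $2$--handles along $\delta\times\{1\}$, and identify $\Sigma$ with $\Sigma\times\{0\}$. An element of $\Mod(\Sigma)$ is \emph{trivial modulo $\delta$} if it extends to a diffeomorphism of $C_\delta$ which is the identity on $\partial C_\delta\setminus\Sigma$.

Let $D=(\Sigma,\alpha^1,\alpha^2,\alpha^3)$ be a relative trisection diagram as in \cite{CGP}, possibly unbalanced. An \emph{isomorphism} of diagrams is a diffeomorphism of surfaces which extends over the three compression bodies $C_{\alpha^k}$. The group of \emph{symmetries} $G(D)\subset\Mod(\Sigma)$ consists of the classes which are trivial modulo each of $\alpha^1,\alpha^2,\alpha^3$.
\end{definition}

\begin{definition}\label{D:Elem}
Let $O_k$ be the diagram on a once-punctured torus in which $\alpha^i$ and $\alpha^j$ are parallel and $\alpha^k$ meets each of them once. A \emph{stabilization} of $D$ is a boundary connected sum of $D$ with copies of $O_1,O_2,O_3$. Let $D_n$ be the stabilization with $n$ copies of each. Extending symmetries by the identity, set $G_\infty(D)=\varinjlim G(D_n)$.

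A system $\delta=\{\delta_1,\dots,\delta_m\}$ is \emph{destabilizing} if, for some $k$, its curves bound disks in $C_{\alpha^i}$ and $C_{\alpha^j}$, and there are disjoint disks $E_1,\dots,E_m$ in $C_{\alpha^k}$ such that $\partial E_r\cap\delta$ is a single transverse point, lying on $\delta_r$. A symmetry is \emph{elementary} if it is trivial modulo some destabilizing system. The elementary symmetries of all the $D_n$ generate a normal subgroup $\E(D)\subset G_\infty(D)$.
\end{definition}

Our first theorem refers to \emph{markings}, which are defined in Section \ref{S:Marked}. Briefly, a marking of a trisection is a decomposition of each sector into $0$-- and $1$--handles, up to slides and cancellations of such handles.

\begin{theorem}\label{T:Natural}
Every relative trisection admits a marking. Let $X$ and $X'$ be marked trisected $4$--manifolds with diagrams $D$ and $D'$. Every isomorphism $f:D\to D'$ extends to a diffeomorphism $X\to X'$ preserving sectors and markings, unique up to isotopy through such diffeomorphisms. If $X=X'$ and $f\in G(D)$, the extension can be chosen to fix $\partial X$, and is then unique up to isotopy rel boundary.
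\end{theorem}

Stabilization can be carried out in a collar of $\partial X$, so these extensions define a homomorphism $\rho:G_\infty(D)\to\Mod(X)$. The main result determines its image and its kernel.

\begin{theorem}\label{T:Main}
For every relative trisection diagram $D$, with marked $4$--manifold $X$, the sequence
\[
1\longrightarrow\E(D)\longrightarrow G_\infty(D)\overset{\rho}{\longrightarrow}\Mod(X)\longrightarrow1
\]
is exact. Furthermore, if $X'$ is a marked trisected $4$--manifold with diagram $D'$, then every diffeomorphism $X\to X'$ taking each $X_i\cap\partial X$ to $X_i'\cap\partial X'$ is isotopic rel boundary to the extension of an isomorphism between stabilizations of $D$ and $D'$.
\end{theorem}

There is no hypothesis on $\pi_1(X)$ or on the open book, and we do not divide out by diffeomorphisms supported in a ball. In particular the theorem describes $\pi_0\Diff^+(S^4)$, although we do not compute that group. Section \ref{S:Examples} treats closed manifolds and shows that both markings and stabilization are necessary.

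The closest predecessor of Theorem \ref{T:Natural} is the work of Boyd, Bregman and Steinebrunner \cite{BBS}, who extend families of \emph{homeomorphisms} over $4$--dimensional $1$--handlebodies and remark that a smooth version would be the natural one for trisections. We follow their use of sphere systems. The idea of keeping a linear structure on each ball, and the word ``parting'', come from the equivariant theorem of Meier and Scott \cite{MS}.

Theorem \ref{T:Main} is a $4$--dimensional counterpart of the theorem of Juh\'asz, Thurston and Zemke \cite{JTZ} on loops of Heegaard diagrams, and like theirs it rests on two-parameter Cerf theory. Surjectivity of $\rho$ refines the stable uniqueness theorem of \cite{GK}, whose passage between handle decompositions and trisections we adapt. Individual diffeomorphisms have often been described by sequences of Kirby moves, most recently in \cite{WW}, but we know of no earlier diagrammatic description of the whole group. Section \ref{S:Links} meets a problem close to Powell's conjecture, for which see \cite{FS,Sc,Ig}. We borrow an induction on disks from \cite{FS} and the use of spare summands from \cite{Sc}, but do not rely on the results of those papers.

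\section{Marked handlebodies and their diffeomorphisms}\label{S:Marked}

We use the following classical facts throughout. The inclusions $O(3)\to\Diff(S^2)$ and $O(4)\to\Diff(S^3)$ are homotopy equivalences, and the diffeomorphisms of a $3$--dimensional handlebody fixing its boundary form a contractible group \cite{H76,H83}. A diffeomorphism of $T^2\times I$ fixing one boundary torus is isotopic to the identity rel that torus \cite{Wa}. Any two Heegaard splittings of a cobordism between surfaces become isotopic after stabilization (Reidemeister--Singer).

Let $A$ be a $3$--dimensional handlebody or the empty set. A \emph{$1$--handlebody on $A$} is a $4$--manifold $Z$, possibly disconnected, built from $A\times I$ by adding $0$--handles and attaching $1$--handles away from $A=A\times\{0\}$. Its \emph{frontier} is $Y=\overline{\partial Z\setminus A}$.

\begin{definition}
A \emph{parting} of $Z$ is a finite set of disjoint properly embedded $3$--balls, with boundaries in the interior of $Y$, which cut $Z$ into \emph{chambers}, together with an isotopy class of identification of each chamber with a standard model. The model is $A\times I$, rel $A$, for the chamber containing $A$, and $B^4$ for the others.

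If a ball has different chambers on its two sides, we may \emph{merge} them: delete the ball, and absorb a $B^4$ chamber into its neighbor as a standard half-ball. A \emph{marking} of $Z$ is a class of partings under merging and isotopy rel boundary. A marking of a relative trisection is a marking of each sector $X_i$, viewed as a $1$--handlebody on $A_i=X_i\cap\partial X$.
\end{definition}

Merging is the usual cancellation of a $0$--handle with a $1$--handle. Standard balls glued in the pattern of a tree form a standard ball, so it does not matter which of two balls is absorbed, and merges commute. A small isotopy of a parting which moves its boundary is achieved by adding parallel copies of the balls and deleting the originals. Hence markings are invariant under isotopies of $Z$.

A Morse function on $Z$, increasing from $A$ to $Y$ and with critical points of index at most $1$, gives a parting by the cocores of its $1$--handles, and every parting arises in this way. A slide of $1$--handles amounts to adding one ball and deleting another. Thus two such functions give the same marking if and only if they are joined by a path of such functions with births and deaths of $0$--$1$ pairs.

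Call a finite set of disjoint spheres in $Y$ \emph{complete} if surgery on it yields a disjoint union of $A$ and $3$--spheres. We work with actual spheres, not isotopy classes. The next argument is a form of Hatcher's \cite{H95}.

\begin{lemma}\label{L:Spheres}
The complete systems in $Y$, ordered by inclusion, form a contractible poset.
\end{lemma}

\begin{proof}
Take a finite subposet, and let $\mathcal S$ be the set of all spheres occurring in it. Choose a complete system $R$ transverse to each member of $\mathcal S$, and a generic base point on each sphere of $R$. Each circle of $s\cap R$, for $s\in\mathcal S$, bounds a disk in $R$ missing the base points. Choose such a disk $d$, with boundary on $s$, minimal under inclusion. Its interior misses $s$ and every member of $\mathcal S$ disjoint from $s$.

Surgery along $d$ gives spheres $s',s''$ which miss $s$ and all those members, and which together meet $R$ in fewer circles than $s$ does. In every system containing $s$, first add $s',s''$ and then delete $s$. The result is complete because $s,s',s''$ cobound a thrice-punctured $S^3$. Both steps preserve order and replace each system by a comparable one, so they change the inclusion of our subposet by a homotopy. Eventually all spheres miss $R$, and then $S\subset S\cup R\supset R$ is a null-homotopy.
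\end{proof}

\begin{lemma}\label{L:LP}
Let $Z$ be a $1$--handlebody on $A$.
\begin{enumerate}[label=(\alph*)]
\item Each complete system bounds a parting in each marking.
\item $\Mod(Z)$ acts freely and transitively on the markings.
\item If $Z$ and $Z'$ are marked, every diffeomorphism $(\partial Z,A)\to(\partial Z',A')$ has a marking-preserving extension, unique up to isotopy rel boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
For a complete system $S$, let $\mathcal P(S)$ be the set of partings with boundary $S$, up to isotopy rel boundary.

A diffeomorphism of boundaries which matches the spheres of two partings extends over their $3$--balls, and then over their chambers, by the facts above. After composing with diffeomorphisms supported inside the chambers, it also matches the identifications. So $\Mod(Z)$ acts transitively on $\mathcal P(S)$. Suppose an element fixes a point of $\mathcal P(S)$. Isotope it to be the identity on the $3$--balls. On each chamber it then fixes the boundary and preserves the class of the identification. Since $\Diff(S^3)\simeq O(4)$ and $\Diff(A,\partial A)$ is contractible, it is isotopic to the identity rel boundary on each chamber. So the action is free.

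For $S\subset S'$, merging gives an equivariant map $\mathcal P(S')\to\mathcal P(S)$, functorial in inclusions. Conversely, a parting with boundary $S$ can be refined to one with boundary $S'$, because each extra sphere bounds a ball in the boundary of its chamber. By Lemma \ref{L:Spheres}, all the $\mathcal P(S)$ are nonempty, and they form a system of bijections with no monodromy. Hence each $\mathcal P(S)$ maps bijectively to the set of markings. This proves (a) and (b). For (c), use (a) to choose partings whose boundaries correspond, and extend as above. Uniqueness follows from (b).
\end{proof}

\begin{repA}
Every relative trisection admits a marking. Let $X$ and $X'$ be marked trisected $4$--manifolds with diagrams $D$ and $D'$. Every isomorphism $f:D\to D'$ extends to a diffeomorphism $X\to X'$ preserving sectors and markings, unique up to isotopy through such diffeomorphisms. If $X=X'$ and $f\in G(D)$, the extension can be chosen to fix $\partial X$, and is then unique up to isotopy rel boundary.
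\end{repA}

\begin{proof}
The model sector of \cite{CGP} is a $1$--handlebody on $A_i\cong P\times I$, where $P$ is the page, so markings exist. The map $f$ extends over the three compression bodies, uniquely up to isotopy. By \cite[Lemma 13]{CGP}, a diffeomorphism of $(P\times I)\#(\#^lS^1\times S^2)$ which is the identity on the sutures and on one page is isotopic to the identity on the other page. So our extension respects the identifications of pages given by the products $A_i$, and extends over each $A_i$, uniquely up to isotopy rel boundary. Now apply Lemma \ref{L:LP}(c) to each sector. If $f\in G(D)$, use the identity on the pages and on the $A_i$. The extension over each compression body, which is a handlebody, is then unique rel boundary.
\end{proof}

\section{Weak trisections}\label{S:Weak}

Fix a marked trisected $4$--manifold $X$, with boundary pieces $A_i$ and pages $P_k=A_i\cap A_j$.

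\begin{definition}
A \emph{weak trisection} $T$ is a decomposition $X=X_1\cup X_2\cup X_3$ which is locally modelled on a trisection and agrees with the given one near $\partial X$, and in which each $X_i$ is a marked $1$--handlebody on $A_i$. Its \emph{walls} $N_k=X_i\cap X_j$ may be arbitrary $3$--manifolds, and $\Sigma=X_1\cap X_2\cap X_3$ may be disconnected. The union of the walls is the \emph{spine}. Isomorphisms of spines are required to fix the pages. We call $T$ \emph{genuine} if each $N_k$ is built from $P_k\times I$ by attaching $1$--handles.
\end{definition}

Let $\Gamma\subset N_k$ be a finite graph, missing $P_k$ and meeting $\Sigma$ only in univalent vertices. To \emph{drill} $\Gamma$ is to transfer a thin neighborhood of $\Gamma$ in $X$ to $X_k$. This adds $0$-- and $1$--handles to $X_k$ and changes $X_i$ and $X_j$ by isotopies, so the result $T_\Gamma$ is a weak trisection. If $V$ is a regular neighborhood of $\Sigma\cup\Gamma$ in $N_k$, the new walls are
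\[
\overline{N_k\setminus V},\qquad N_i\cup_\Sigma V,\qquad N_j\cup_\Sigma V.
\]
Graphs with the same $V$ differ by isotopies and by collapses and expansions of edges, so $T_\Gamma$ and its marking depend only on $V$. An arc is \emph{trivial} if it cobounds a \emph{bridge disk} with an arc of $\Sigma$. Drilling a trivial arc in $N_k$ is stabilization by $O_k$.

Conversely, suppose a sphere in the frontier of $X_k$ meets $\Sigma$ in one circle. By Lemma \ref{L:LP}(a) it bounds a ball of a parting in the given marking. Cutting $X_k$ along this ball shows that $T$ is obtained from another weak trisection by drilling an arc.

Definitions \ref{D:Sym} and \ref{D:Elem} make sense for the spine of any genuine weak trisection. Reserve three disjoint intervals of the binding, and always add $O_k$ at the $k$th. Let $\G$ be the groupoid whose objects are genuine spines and whose morphisms are isotopy classes of isomorphisms between stabilizations, modulo further stabilization and elementary symmetries. Thus
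\[
\operatorname{Aut}_\G(D)=G_\infty(D)/\E(D).
\]
By Lemma \ref{L:LP}(c), an isomorphism $f$ between the spines of two weak trisections extends to a marking-preserving diffeomorphism, with a well defined class $\rho(f)\in\Mod(X)$. The next lemma shows that $\rho$ is defined on morphisms of $\G$.

\begin{lemma}\label{L:Elem}
If $f$ is elementary then $\rho(f)=1$.
\end{lemma}

\begin{proof}
The destabilizing system $\delta$ exhibits the trisection as $T_\Gamma$, with $V=C_\delta\subset N_k$. The extensions of $f$ over $V$ and $\overline{N_k\setminus V}$ form a diffeomorphism of the handlebody $N_k$ fixing its boundary. This is isotopic to the identity rel boundary. Extend the isotopy to $X$, preserving $T$. Its final diffeomorphism preserves $T_\Gamma$ with its marking, and induces $f$.
\end{proof}

\begin{prop}\label{P:Drill}
One can assign an object $[T]$ of $\G$ to the spine of each weak trisection, a morphism $[\varphi]$ functorially to each isotopy class of isomorphisms of spines, and a morphism $d_\Gamma:[T]\to[T_\Gamma]$ to each drilling, with the following properties.
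\begin{enumerate}[label=(\alph*)]
\item The $d_\Gamma$ commute with isomorphisms of spines.
\item The morphism $d_\Gamma$ depends only on $V$, and is the evident isomorphism when $V$ is a collar. If $\Gamma\subset\Gamma'$, then $d_{\Gamma'}=d_{\Gamma'\setminus\Gamma}\,d_\Gamma$.
\item Drillings of disjoint graphs in different walls commute.
\item Genuine spines and their isomorphisms are assigned to themselves. Also $\rho(d_\Gamma)=1$, and $\rho([F])=F$ for every marking-preserving diffeomorphism $F$ between weak trisections which fixes $\partial X$.
\end{enumerate}
\end{prop}

\begin{proof}
Call $\Gamma\subset N_k$ \emph{full} if $\overline{N_k\setminus V}$ is built from $P_k\times I$ with $0$-- and $1$--handles. Every graph lies in a full one.

First let $T$ be genuine and $\Gamma$ full, so that $V$ is half of a Heegaard splitting of $N_k$. After adding enough trivial arcs at the reserved interval, an isotopy of $N_k$ rel boundary takes $V$ to the region determined by standard trivial arcs. This gives an isomorphism from a stabilization of $T_\Gamma$ to a stabilization of $T$. Let $d_\Gamma$ be its inverse. Two choices differ by a symmetry which extends over the standard $V$ and is the identity on $\Sigma$, hence by an elementary symmetry. Properties (a), (b) and (d) follow directly in this case.

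For (c), let $\Gamma\subset N_k$ and $\Gamma'\subset N_j$ be full, and add trivial arcs to both. Move $\Gamma$ to standard position by isotopies and edge slides. By general position its endpoints can avoid those of $\Gamma'$. By (a) and (b), this motion does not affect whether the square of drillings commutes. Then move $\Gamma'$ in the same way. For standard arcs the square commutes by definition.

Now let $T$ be arbitrary, and drill a full graph in each wall. The resulting spine is connected, since $X$ is connected and each component of a sector has connected frontier. Each component of a wall meets $\Sigma$ in a connected surface. So $\Sigma$ is connected and the result is genuine. Call its spine $[T]$.

Nested triples of full graphs give spines related by the morphisms already constructed, transitively by (b) and (c). Any finitely many triples lie in a common full triple, after a small isotopy fixing prescribed common subgraphs, and by (a) and (b) such an isotopy is compatible with these morphisms. Thus all choices of $[T]$ are canonically identified. Define $[\varphi]$ using triples which correspond under $\varphi$, and define $d_\Gamma$ by computing both $[T]$ and $[T_\Gamma]$ from one full triple containing $\Gamma$. Each property reduces to the case already treated.
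\end{proof}

\section{Weak trisections and Morse functions}\label{S:Morse}

Fix a function and a gradient-like field near $\partial X$ which exhibit $X$ as a cobordism with product sides between two copies of $P\times I$, at levels $0$ and $1$. Arrange that $A_1$ is the part of $\partial X$ below level $\frac13$, and that $A_2=P_3\times[\frac13,\frac23]$. All our functions and fields extend these, so the functions form a convex set. A \emph{Morse datum} $m=(h,v)$ is a Morse function together with a gradient-like field which is standard in Morse charts.

We need the following facts from \cite{Ce,HW}.
\begin{enumerate}
\item In a generic two-parameter family of functions, the non-Morse functions form birth--death curves with finitely many double points and cusps. At a cusp there is one degenerate point, with germ $\pm x^4$ plus a nondegenerate quadratic form, and it is unfolded in the standard way.
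\item A \emph{box} for $h$ is an embedded $B^3\times I$ on which $h$ is an increasing affine function of the last coordinate. Crossing a birth--death curve is homotopic, continuously along any arc of the curve, to an \emph{elementary birth}. This implants in a box the standard cancelling pair of indices $r,r+1$, which is invariant under $O(r)\times O(3-r)$.
\item A family of Morse functions over a disk has a family of Morse data extending any given one over the boundary. Generically, trajectories from $p$ up to $q$ occur in codimension $\ind p-\ind q+1$.
\item Two consecutive critical values can be exchanged, keeping $v$, if no trajectory joins the critical points.
\end{enumerate}

Call a critical point \emph{low}, \emph{middle} or \emph{high} according as its index is less than, equal to or greater than $2$. A \emph{slide} is a trajectory between middle points. An \emph{inversion} is a trajectory going up to a point of a strictly lower class. A datum with neither is \emph{regular}. Generic paths of data have finitely many slides and no inversions.

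If $m$ has no inversion, rearrange $h$ so that the low, middle and high points lie respectively below, inside and above $W=h^{-1}[\frac13,\frac23]$. The choice of rearrangement is convex. Let $Y=h^{-1}(\frac13)$, and let $L(m)\subset Y$ be the set of points whose trajectories end at middle points. For regular $m$ this is the attaching link of the $2$--handles, and in the other cases we meet it is a graph.

For a neighborhood $H\subset Y$ of $P_3\cup L(m)$, define $T(m,H)$ as follows. Let $X_1=\{h\le\frac13\}$, let $X_2$ be the complement in $W$ of the trajectories through $Y\setminus H$, and let $X_3$ be the remainder. The function $h$ marks $X_1$ and $X_3$. If $m$ is regular and $H$ is thin, $X_2$ consists of a collar and the $2$--handles, which are marked by their Morse charts. We write $T(m)$ for this weak trisection.

Call $H$ \emph{admissible} if it is a regular neighborhood of the union of $P_3$ with a graph containing $L(m)$. Equivalently, $H\setminus L(m)$ is built from collars of $P_3$ and of its ends with $0$-- and $1$--handles. The flow identifies this manifold with its counterpart in any other regular level of $W$, so admissibility can be tested in any level. If $m$ is regular and $H$ is admissible, then $T(m,H)$ is obtained from $T(m)$ by drilling in $N_2$. Write $d_H$ for the corresponding morphism.

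\subsection{Paths of Morse functions}
Let $m_t$ be a generic path of data with regular ends, and suppose $H_t$ is an isotopy of admissible neighborhoods. The isotopy $T(m_t,H_t)$ induces an isomorphism of spines $\varphi$. The \emph{transport} along the path is
\[
d_{H_1}^{-1}\,[\varphi]\,d_{H_0}:[T(m_0)]\longrightarrow[T(m_1)].
\]

Every generic path is a concatenation of such paths. Indeed, at a slide a belt circle crosses an attaching circle in an intermediate level. A thin neighborhood of this singular link remains admissible at nearby times, when it is a neighborhood of the link and one short arc. Any admissible $H_t$ is locally obtained from these minimal choices by drilling, so Proposition \ref{P:Drill}(a),(b) shows that transport is well defined.

During a slide, the relevant component of $X_2$ is a union of two $2$--handles meeting in a $3$--ball. This parting varies by isotopy and defines the marking both before and after the slide. Hence $\rho$ is trivial on every transport.

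\begin{lemma}\label{L:Morse}
Transport is trivial along a generic loop of data whose functions bound a disk of Morse functions.
\end{lemma}

\begin{proof}
Extend the data generically over the disk. Slides occur along curves, and transport across such a curve is locally constant by Proposition \ref{P:Drill}(a). There are finitely many exceptional parameters, each with two slides or with one inversion. Tangencies between the crossing circles have codimension three and do not occur. It suffices to treat a small circle around an exceptional parameter $z=0$. In the first two cases below we find one $H$ which is admissible all the way around the circle. The family $T(m_z,H)$ then extends over the small disk, so the transport is trivial.

\emph{Case 1: two slides which are not consecutive.} Choose a level above the lower ends of both slides and below their upper ends. In this level $L(m_0)$ is a link with two double points. Take $H$ to be a thin neighborhood of it, together with a collar of $P_3$.

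\emph{Case 2: consecutive slides $q_1\to q_2\to q_3$.} Use a Morse chart at $q_2$. Just below $q_2$ we have coordinates $(u,y)\in S^1\times\R^2$, just above it we have $(x,w)\in\R^2\times S^1$, and the flow takes $(u,rw)$ to $(ru,w)$ for $r>0$. The belt circle of $q_1$ is a curve in the first chart, and the attaching circle of $q_3$ is a curve in the second.

A trajectory from $q_1$ to $q_3$ is a pair of points on these curves with $y=rw$ and $x=ru$. For $r=0$ these are the transverse equations of the two given slides. By the implicit function theorem, the solutions with $r>0$ form one further ray of slides, generically tangent to neither of the other two curves of slides. This picture persists while we straighten the two circles near their crossing points. So we may take them to be
\[
\{u=u_0,\ y\in\R w_0+sw_0^\perp\}\quad\text{and}\quad\{w=w_1,\ x\in\R u_1+tu_1^\perp\},
\]
where $z=(s,t)$, $u_0\ne\pm u_1$ and $w_0\ne\pm w_1$.

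Work below $q_2$, in a solid torus $S^1\times B^2$, and consider the annulus $S^1\times(B^2\cap\R w_1)$. The attaching circle of $q_2$ is its core. The attaching circle of $q_3$ appears in the annulus as an arc missing the core if $t\ne0$, and as two radial segments if $t=0$. The belt circle of $q_1$ appears as a chord of a meridian disk, piercing the annulus once. In all cases the core, the arc or segments, and the piercing point lie in a graph onto which the annulus collapses. Thus the solid torus, together with thin tubes around the rest of $L(m_z)$ and a collar of $P_3$, is admissible for all small $z$.

\emph{Case 3: an inversion.} Replacing $h$ by $1-h$ exchanges the roles of $X_1$ and $X_3$, so assume that the inversion goes from a middle point $q$ up to a point $p$ of index $1$. Order the critical points as follows: the other low points, $q$, $p$, the other middle points, the high points. Let $M$ be a level between $q$ and $p$.

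We may assume that everything above $M$ is independent of $z$, that the belt circle of $q$ is $\{z\}\times S^1$ in a solid torus $U=B^2\times S^1\subset M$, and that a foot of $p$ is at $e=(0,1)$. The attaching circles which run over $p$ meet $U$ in straight rays from $e$, in generic directions. Let $b$ be a very small ball about $e$. For $z$ on our circle, let $a_z\subset B^2\times\{1\}$ be the radial arc from $\partial b$ to $\partial U$ in the direction $-z$. It misses the rays.

In the level above $p$, let $H_z$ consist of $U\setminus\nu(b\cup a_z)$, thin tubes around the attaching circles, and a collar of $P_3$. This is admissible. Indeed, in polar coordinates about $e$, the nearby part of $U\setminus\nu(b\cup a_z)$ is a disk times an interval. The rays are vertical and the belt circle is a graph over an embedded arc of the disk. Joining each ray to that arc by a path in the disk gives the required graph. The transport is therefore given by the loop $T(m_z,H_z)$.

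Let $Q$ be the $2$--handle of $q$ with outgoing face $U$. Define $T^*$ as follows. Its first sector consists of the part of $X$ below $M$ and outside $Q$, a shallow half-ball of $Q$ under $b$, and the handle of $p$. Its second sector consists of the rest of $Q$, the other $2$--handles and the collar on $A_2$. The third is the remainder. In the first sector the handle of $p$ has a free end, and in the second the pieces meet in $3$--balls. So $T^*$ is a weak trisection, independent of $z$.

The loop $T(m_z,H_z)$ is isotopic to the loop $T^*_{a_z}$. The former is obtained by removing from $Q$ the whole column under $\nu(b\cup a_z)$, and this column can be retracted upwards to a shallow groove. Since $a_z$ is an isotopy of arcs in a wall of the fixed $T^*$, Proposition \ref{P:Drill}(a) shows that the loop acts trivially.
\end{proof}

\subsection{Births}
Let $m$ be regular. Call a box \emph{generic} if $v$ is vertical in it, and every trajectory through it starts at a low point or at level $0$ and ends at a high point or at level $1$. For a single trajectory this condition fails in codimension two. So, by shrinking boxes and perturbing $v$, we can make any box or path of boxes generic.

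A birth in a generic box changes $T(m)$ only inside the box, which we may take to meet the old spine in a $3$--ball of $N_2$. After a $0$--$1$ or $3$--$4$ birth this part of the spine is still a $3$--ball. The transport is defined to be the isomorphism of spines supported there, which is unique up to isotopy.

A $1$--$2$ birth has the effect of drilling a point of $N_2$ and then a trivial arc in the new $3$--ball of $N_1$. Define the transport to be the composite of these two drilling morphisms. Births of $2$--$3$ pairs are treated symmetrically. The new $1$-- and $2$--handle together form a standard half-ball on $X_1$, and undoing the two drillings is their standard cancellation. So markings are preserved, and $\rho$ is trivial on this transport.

We record why this morphism involves no choice:
\begin{quote}
$(*)$ If the spine inside a ball is isomorphic to the result of these two drillings, the composite morphism depends only on that ball.
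\end{quote}
Indeed, inside the ball $N_3$ is a solid torus, and $N_2$ is a once-punctured solid torus with the same meridian. The drilled arc is recovered from a meridian disk in each, with common boundary, and this pair of disks is unique up to isotopy of the spine. The remaining identifications are between $3$--balls, rel boundary.

We now have a transport for every generic path of functions equipped with data.

\begin{prop}\label{P:Cerf}
Transport along every generic loop is trivial.
\end{prop}

\begin{proof}
Fill the loop by a generic disk of functions. The Morse regions are handled by Lemma \ref{L:Morse}. Along an arc of a birth--death curve, choose a path of generic boxes. The birth then commutes with the isotopies and slides that occur, by Proposition \ref{P:Drill}(a)--(c), since the graphs being drilled are disjoint. For the same reason two births commute at a double point. Thus transport is invariant under homotopies without cusps, and it remains to consider a small circle around a cusp. By the symmetry $h\mapsto1-h$, the three critical points inside the cusp may be assumed to have indices $(0,1,0)$, $(1,0,1)$, $(1,2,1)$ or $(2,1,2)$.

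In the first three cases, we begin by changing the function away from the degenerate point. Any two functions with the same germ there are joined by a generic path fixing the germ. Adding the local unfolding to this path gives a homotopy without cusps between the two small circles. We may therefore assume that the function is obtained by implanting a $0$--$1$ pair in a generic box, and replacing one of the two new points by the degenerate germ. The whole loop is then supported in this box, and it involves no slides. When the box contains no middle point, it meets the spine in a $3$--ball. When it contains one, $(*)$ applies throughout and identifies the birth morphism with the inverse of the death morphism. So the transport is an automorphism supported in a $3$--ball of $N_2$, which is trivial.

In the last case the germ is $-x^4-y^2+|w|^2$, with $w\in\R^2$. Choose the fields to be invariant under $O(1)\times O(2)$ near this point, and generic elsewhere. The degenerate point behaves like a $2$--handle involved in no slide, and everything below changes the spine only over a solid torus $H_0$ around its attaching circle.

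Inside the cusp there are middle points $q,q'$ and a point $p$ of index $1$, whose core bisects the old core disk. The belt sphere $S$ of $p$ meets each of the attaching circles $K,K'$ of $q,q'$ once. Join these two points by an arc $\tau\subset S$, and let $H$ be a thin neighborhood of $P_3\cup L(m)\cup\tau$.

At one edge of the cusp, $p$ and $q'$ are born in a box centered on the $x$--axis. This box is not generic, since its axis runs up to $q$. In the level just above the box, the trajectories from $p$ and $q'$ fill a disk $\Omega$, bounded by the belt circle of $q'$. The circle $K$ pierces $\Omega$ at its center, and $\tau$ is a radius. Make the box generic by moving $K$ along $\tau$, across $\partial\Omega$, and out of the box. This is one slide, during which $H$ stays admissible and $H\cap S$ stays a disk. Afterwards $H$ is a neighborhood of $P_3$, the link, and an arc $\tau'$ from $K$ to $K'$ missing $S$. The same happens at the other edge, with $q$ and $q'$ exchanged.

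Since $H\cap S$ is always a disk, $T(m,H)$ is obtained throughout from a continuously varying weak trisection $T^\flat$ by drilling the core of $p$. Initially, $T^\flat$ comes from the weak trisection before the birth by drilling a point together with $\tau'$. This graph is an arc with a free end, so its region $V$ is a collar. By Proposition \ref{P:Drill}(b),(c), the birth followed by $d_H$ is thus an isomorphism of spines followed by the drilling of the core of $p$. The same holds at the other edge. By Proposition \ref{P:Drill}(a), the transport around the cusp is an automorphism of the spine supported over $H_0$. There the spine consists of two solid tori and a copy of $T^2\times I$ whose outer boundary is fixed, so the automorphism is isotopic to the identity.
\end{proof}

For any two regular data we obtain a canonical morphism $\theta(m,m'):[T(m)]\to[T(m')]$. These morphisms are transitive, commute with diffeomorphisms, and satisfy $\rho(\theta)=1$. Fix a regular datum $m_*$, and for a diffeomorphism $F$ fixing a neighborhood of $\partial X$ set
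\[
\sigma(F)=\theta(Fm_*,m_*)\,[F].
\]
If $F_t$ is an isotopy from the identity to $F$, the transport along $F_tm_*$ is $[F]$, so $\sigma(F)=1$. We have proved the following.

\begin{cor}\label{C:Sigma}
The map $\sigma:\Mod(X)\to\operatorname{Aut}_\G[T(m_*)]$ is a homomorphism, and $\rho\sigma=\mathrm{id}$.
\end{cor}

\section{Surgery links, and proof of the main theorem}\label{S:Links}

It remains to compare a given trisection canonically with $T(m_*)$. We refer to the decomposition $N_3\cup_\Sigma N_1$ of the frontier of $X_2$ as the \emph{splitting} of $T$.

\begin{definition}
A \emph{surgery link} for $T$, or for its splitting, is a framed link $L\subset N_3$ such that $N_3$ is a regular neighborhood of the union of $P_3$ with a graph containing $L$, and surgery on $L$ turns $N_3$ into $N_1$, rel $\Sigma$.
\end{definition}

Every relative trisection has a surgery link, because the pair $(\alpha^3,\alpha^1)$ is standard. Given $L$, Lemma \ref{L:LP}(c) and \cite[Lemma 13]{CGP} identify $X_2$ with the trace of the surgery, preserving markings and uniquely up to isotopy. Choose Morse functions on $X_1$ and $X_3$ representing their markings. We obtain a regular datum $m_L$ with $T=T(m_L,N_3)$, and we put
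\[
\kappa(T,L)=\theta(m_L,m_*)\,d_{N_3}^{-1}:[T]\longrightarrow[T(m_*)].
\]
Two choices of $m_L$ are joined by a path with only $0$--$1$ and $3$--$4$ births, along which $T(m,N_3)$ is constant. So $\kappa(T,L)$ is well defined, and $\rho(\kappa)=1$. Directly from the definitions,
\begin{align}
\kappa(FT,FL)\,[F]&=\sigma(F)\,\kappa(T,L),\label{E:Nat}\\
\kappa(T_\Gamma,L)\,d_\Gamma&=\kappa(T,L)\qquad\text{for }\Gamma\subset N_2.\label{E:Two}
\end{align}

A \emph{bubble} is a pair $(\Delta,E)$ of disks in $N_3$ and $N_1$ whose boundaries lie in $\Sigma$ and meet once. Removing it gives a smaller splitting. A surgery link $J$ for the smaller splitting extends to a surgery link $J(\Delta,E)$, by adding a copy of $\partial E$ pushed into $N_3$ with the surface framing.

Drilling a trivial arc $a$ in $N_1$ or $N_3$, with a chosen bridge disk, creates a bubble. If $L^+$ is the resulting extension of $L$, then
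\begin{equation}\label{E:Birth}
\kappa(T_a,L^+)\,d_a=\kappa(T,L).
\end{equation}
To see this, perform a birth next to $\Sigma$ and join the new attaching circle to $N_3$ by a short arc. As in the proof of Proposition \ref{P:Cerf}, the drilled point and the short arc together change $T$ only by an isotopy. What remains is the drilling of $a$.

Call two surgery links \emph{equivalent} if they are the attaching links at the ends of a generic path of Morse data on the trace, without births, along which $N_3$ stays admissible. Equivalent links have the same $\kappa$. The relation depends only on the splitting, and turning the trace upside down shows that it is symmetric in $N_3$ and $N_1$.

\begin{lemma}\label{L:Bubble}
If $(\Delta,E)$ and $(\Delta',E)$ are bubbles with $\Delta\cap\Delta'=\emptyset$, then $J(\Delta,E)$ and $J(\Delta',E)$ are equivalent. The same holds for bubbles $(\Delta,E)$ and $(\Delta,E')$ with $E\cap E'=\emptyset$.
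\end{lemma}

\begin{proof}
By symmetry we need only prove the first statement. The smaller splitting has wall $N_3'=N_3\cup\nu(E)$. Let $c$ be the cocore of $\nu(E)$. Then $\Delta$ and $\Delta'$ are bridge disks for $c$, and their union is a properly embedded disk $\Theta\subset N_3'$. Each of our two links consists of the $0$--framed meridian of $c$ and a copy of $J$, which crosses $\Theta$ on one side of $c$ or the other. Call a disk $\Theta$ \emph{good} if these links are equivalent. This depends only on the isotopy class of $\Theta$.

Let $\Lambda\supset J$ be a graph such that $N_3'$ is a regular neighborhood of $P_3\cup\Lambda$. Boundary-parallel disks, and meridian disks of edges of $\Lambda$ outside $J$, are good because the two links coincide. For the meridian disk of an edge of $J$, the links differ by one slide over the meridian of $c$. At the moment of the slide, the singular link lies in the graph obtained by inserting that circle into the edge. Since $N_3$ is a regular neighborhood of $P_3$ and this graph, the disk is good.

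Suppose three disjoint disks, together with a pair of pants in $\Sigma$, bound a ball. There is an arc in this ball with three bridge disks whose pairwise unions are parallel to the three given disks. So if two of these are good, the third is good. Thus band sums of good disks are good.

A disk missing all the meridian disks of $\Lambda$ is an iterated band sum of copies of them. Any other disk is, by surgery along an outermost arc of a meridian disk, a band sum of two disks with fewer intersections. By induction every disk is good.
\end{proof}

\begin{lemma}\label{L:Collar}
If the frontier of $X_2$ is diffeomorphic to $P\times I$, then $\kappa(T,L)$ is independent of $L$.
\end{lemma}

\begin{proof}
Let $L$ and $L'$ be surgery links. There is no $S^1\times S^2$ summand, so the graph containing $L$ can be taken to consist of $L$ and one arc from each component to $P_3$. Hence $L$ exhibits the splitting as the trivial splitting of $P\times I$ summed with disjoint bubbles $(\Delta_r,E_r)$, $1\le r\le g$. The link $L'$ gives another such description, with the same $g$.

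Drill a diameter $a_r$ of each $E_r$, and put $a=\bigcup a_r$. In $T_a$, dropping the subscript $r$, consider the following disks. In $N_1$ there are the two halves $E^-,E^+$ of $E$, and a parallel copy $E^0$ of $E$. In $N_3$ there are the meridian disk $\Delta^a$ of $a$, and a copy $\Delta^-$ of $\Delta$ which meets $E^-$ and misses $E^+$. Consecutive bubbles in the sequence
\[
(\Delta^a,E^-),\qquad(\Delta^-,E^-),\qquad(\Delta^-,E^0)
\]
satisfy the hypothesis of Lemma \ref{L:Bubble}. Apply \eqref{E:Birth} with the bridge disks $E^-$, and then apply that lemma for one $r$ at a time. We find
\[
\kappa(T,L)=\kappa(T_a,J\cup L^0)\,d_a,\qquad\kappa(T,L')=\kappa(T_a,J'\cup L^0)\,d_a.
\]
Here $L^0$ is the link belonging to the bubbles $(\Delta^-_r,E^0_r)$, and $J,J'$ are surgery links for the splitting $\mathcal H$ obtained by removing those bubbles.

These bubbles are copies of the original ones, and they miss the bridge disks $E_r^+$. So we may regard $a$ as a collection of small trivial arcs, and place the bubbles near the binding, away from $a$. Then $\mathcal H$ is the trivial splitting of $P\times I$ with $a$ drilled.

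Both $J$ and $J'$ put $\mathcal H$ in the standard form of the first paragraph. Hence there is an automorphism $\gamma$ of $\mathcal H$, fixing the pages and a neighborhood of the binding, with $\gamma(J)=J'$. The wall $N_3$ of the trivial splitting is a collar of $P_3$, so we may assume that $\gamma$ is the identity on it. Extend $\gamma$ by the identity over the bubbles. It becomes a diffeomorphism of the wall $N_1$ of $T$ which fixes the boundary and preserves the region $V$ determined by $a$.

As in Lemma \ref{L:Elem}, $\gamma$ is the restriction of a diffeomorphism $F$ of $X$ which is isotopic to the identity through diffeomorphisms preserving $T$, and which preserves $T_a$ with its marking. Then $\sigma(F)=1$, and $[F]$ is the identity of $[T_a]$ by Proposition \ref{P:Drill}(a),(b). Since $F(J\cup L^0)=J'\cup L^0$, equation \eqref{E:Nat} finishes the proof.
\end{proof}

\begin{prop}\label{P:Indep}
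For genuine $T$, the morphism $\kappa(T,L)$ is independent of $L$.
\end{prop}

\begin{proof}
First consider any weak trisection $T'$ in which $X_2$ has frontier $P\times I$. Drilling full graphs in $N_1$ and $N_3$, with enough trivial arcs, makes the splitting standard and so provides a surgery link $L$. Put $\kappa(T')=\kappa(T'_\Gamma,L)\,d_\Gamma$. Two choices of $\Gamma$ have a common full enlargement. After adding trivial arcs, this enlargement is obtained from each choice by drilling trivial arcs, by Reidemeister--Singer. So \eqref{E:Birth} and Lemma \ref{L:Collar} show that $\kappa(T')$ is independent of all choices.

Now let $T$ be genuine. Call a system of spheres $S$ in the frontier of $X_2$ \emph{minimal} if surgery on it yields $P\times I$. Take such an $S$ transverse to $\Sigma$. Drilling an arc lying in $S$ changes $S\cap\Sigma$ by a band move, and drilling a point adds a circle. So there is a graph $\Gamma\subset S$ after whose drilling each sphere meets $\Sigma$ in one circle. Then $T_\Gamma$ is obtained by drilling arcs $\Lambda\subset N_2$ from a weak trisection $T'$ of the kind just considered. Put
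\[
\kappa(T;S,\Gamma)=\kappa(T')\,d_\Lambda^{-1}\,d_\Gamma.
\]

Let $(S,\Gamma)$ and $(S',\Gamma')$ be two choices with $S\cap S'=\emptyset$. Enlarge $\Gamma\cup\Gamma'$ away from the spheres to a graph $\Gamma''$, so that each piece obtained by surgery on $S\cup S'$ has a standard splitting. These pieces are $P\times I$ and $3$--spheres. The bubbles in them give a single link $L''$ which is a surgery link both after surgery on $S$ and after surgery on $S'$. By \eqref{E:Two} and Proposition \ref{P:Drill}(b),(c), both choices yield $\kappa(T_{\Gamma''},L'')\,d_{\Gamma''}$.

Comparing with a parallel copy of $S$, we see that $\kappa(T;S,\Gamma)$ does not depend on $\Gamma$. Every complete system contains a minimal one. So by Lemma \ref{L:Spheres}, any two minimal systems are joined by a chain in which consecutive systems are disjoint. Hence $\kappa(T;S,\Gamma)$ does not depend on $S$ either.

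Finally, let $L$ be a surgery link for $T$. The meridian circles of the edges of its graph outside $L$ bound disks in both $N_3$ and $N_1$. A subset of the resulting spheres is a minimal system $S$, and $\kappa(T,L)=\kappa(T;S,\emptyset)$ by \eqref{E:Two}.
\end{proof}

We write $\kappa(T)$ for this common value, and turn to the main theorem.

\begin{repB}
For every relative trisection diagram $D$, with marked $4$--manifold $X$, the sequence
\[
1\longrightarrow\E(D)\longrightarrow G_\infty(D)\overset{\rho}{\longrightarrow}\Mod(X)\longrightarrow1
\]
is exact. Furthermore, if $X'$ is a marked trisected $4$--manifold with diagram $D'$, then every diffeomorphism $X\to X'$ taking each $X_i\cap\partial X$ to $X_i'\cap\partial X'$ is isotopic rel boundary to the extension of an isomorphism between stabilizations of $D$ and $D'$.
\end{repB}

\begin{proof}
Let $T_n$ be the marked trisection of $X$ with diagram $D_n$. By Lemma \ref{L:Elem}, $\E(D)\subset\ker\rho$.

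Conversely, let $f\in G(D_n)$, and let $F$ be its marking-preserving extension. Then $FT_n=T_n$, so \eqref{E:Nat} and Proposition \ref{P:Indep} give
\[
[f]=\kappa(T_n)^{-1}\,\sigma(F)\,\kappa(T_n)\quad\text{in }G_\infty(D)/\E(D).
\]
If $\rho(f)=1$ then $\sigma(F)=1$, and so $f\in\E(D)$.

For any $F\in\Mod(X)$, the element $\kappa(T_0)^{-1}\sigma(F)\kappa(T_0)$ is mapped to $F$ by $\rho$, by Corollary \ref{C:Sigma}. Thus $\rho$ is surjective.

For the last statement, let $F:X\to X'$ be the given diffeomorphism. After an isotopy rel boundary, the marked trisection of $X'$ pulls back to a marked trisection $T'$ of $X$ which agrees with $T_0$ near $\partial X$. The morphism $\kappa(T')^{-1}\kappa(T_0)$ is represented by an isomorphism between stabilizations whose extension is isotopic to the identity. Composing this isomorphism with $F$ gives the required one.
\end{proof}

\section{Examples}\label{S:Examples}

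\subsection{The product $S^1\times B^3$}
Let $D$ be the annulus with no curves, so that $X=S^1\times B^3$ and $G(D)$ is trivial. Budney and Gabai \cite{BG} showed that $\Mod(X)$ is not finitely generated. Thus stabilization cannot be omitted from Theorem \ref{T:Main}.

Moreover, $X$ can be shrunk into the interior of $X_1$, so every element of $\Mod(X)$ has a representative supported there. The identity of $D$ therefore has infinitely many non-isotopic extensions which preserve the sectors and fix the boundary. So markings cannot be omitted from Theorem \ref{T:Natural}.

\subsection{Closed manifolds}
Let $\widehat X$ be a closed trisected $4$--manifold with central surface $\widehat\Sigma$. Removing a small ball centered on $\widehat\Sigma$ leaves a relatively trisected manifold $X$ with disk pages. Its diagram $D$ is the original diagram with a disk removed. Pushing this disk around loops in the unit tangent bundle of $\widehat\Sigma$ gives elements of $G(D)$, which we call \emph{disk pushes}.

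\begin{cor}\label{C:Closed}
The group $\pi_0\Diff^+(\widehat X)$ is the quotient of $G_\infty(D)$ by the normal subgroup generated by the elementary symmetries and the disk pushes.
\end{cor}

\begin{proof}
Isotopy extension gives an exact sequence
\[
\pi_1(\operatorname{Fr}\widehat X)\longrightarrow\Mod(X)\longrightarrow\pi_0\Diff^+(\widehat X)\longrightarrow1,
\]
where $\operatorname{Fr}$ denotes the oriented frame bundle and the first map pushes the removed ball. The sectors frame the normal bundle of $\widehat\Sigma$, so its unit tangent bundle maps to $\operatorname{Fr}\widehat X$. This map is onto on fundamental groups, because the maps $\widehat\Sigma\to\widehat X$ and $SO(2)\to SO(4)$ are.

A disk push extends to a sector-preserving isotopy of $\widehat X$, whose final diffeomorphism is the corresponding push of the ball. This diffeomorphism preserves the markings of the sectors of $\widehat X$, and these correspond bijectively to the markings of the sectors of $X$ by Lemma \ref{L:LP}(b). So $\rho$ takes the disk pushes onto the image of $\pi_1(\operatorname{Fr}\widehat X)$. Now apply Theorem \ref{T:Main}.
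\end{proof}

\subsection{The $4$--sphere}
Let $D$ be the disk with no curves, so that $D_n$ is the standard genus $3n$ diagram of $S^4$ with a disk removed. The disk pushes of $D$ are trivial, and Corollary \ref{C:Closed} gives
\[
\pi_0\Diff^+(S^4)\cong G_\infty(D)/\E(D).
\]
In particular, $\Diff^+(S^4)$ is connected if and only if every symmetry of every $D_n$ becomes, after stabilization, a product of elementary symmetries.

\end{document}
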